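\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\par\nopagebreak\noindent}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}\par\nopagebreak\noindent}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Uniqueness of blow-ups at isolated singularities of the thin obstacle problem}
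\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
\noindent{\small We consider the thin obstacle problem of order $s\in(0,1)$ in any dimension; for $s=1/2$ this is the Signorini problem. We prove that if one blow-up at a point has an isolated singularity, then it is the only blow-up, and the convergence has a logarithmic rate. There is no restriction on the frequency and no integrability assumption. For the zero obstacle, the free boundary near such a point is a $C^1$-small graph over a cone. The main step shows that the energy on the sphere reduces to a real analytic function of finitely many variables, in spite of the constraint. It rests on a pointwise expansion at the edge of the contact set, which we obtain from a blow-up argument and a Liouville theorem.}

\medskip
\noindent{\small{\bf AMS Classification:} 35R35, 35B44, 35J70.}

\noindent{\small{\bf Keywords:} Thin obstacle problem, fractional Laplacian, uniqueness of blow-ups, {\L}ojasiewicz inequality, epiperimetric inequality.}

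\section{Introduction}

\subsection{The thin obstacle problem}

This paper concerns the behavior of solutions to the thin obstacle problem at free boundary points of arbitrary frequency. Let $n\ge2$, $s\in(0,1)$ and $a=1-2s$, and write $X=(x,t)\in\R^n\times\R$. We consider a function $u\in H^1(B_1,|t|^a)$, even in $t$, which satisfies
\begin{equation}\label{eq:thin}
\left\{\begin{array}{ll}
u\ge0&\mbox{on } B_1\cap\{t=0\},\\[2pt]
\dv(|t|^a\nabla u)\le|t|^af&\mbox{in } B_1,\\[2pt]
\dv(|t|^a\nabla u)=|t|^af&\mbox{in } B_1\setminus\{t=0,\ u=0\},
\end{array}\right.
\end{equation}
where $|f(X)|\le C|X|^{m-2}$ for some $m\ge2$. Equivalently, $u$ minimizes $\int_{B_1}|t|^a(|\nabla u|^2+2fu)$ among the even functions with the same boundary values which are nonnegative on $\{t=0\}$. The set $\{t=0,\ u=0\}$ is the contact set, and its boundary in $\{t=0\}$ is the free boundary. The model case is $f=0$, and then $m$ is arbitrary. The obstacle problem for $(-\Delta)^s$ with an obstacle of class $C^m$ reduces to (\ref{eq:thin}) around each free boundary point (see \cite{CSS,GR}).

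Let $S=\dd B_1$, let $\mu$ be the surface measure of $S$ multiplied by $|t|^a$, and let $\|\cdot\|$ be the norm of $L^2(S,\mu)$. We set
$$H(\rho)=\|u(\rho\,\cdot)\|,\qquad \tilde u_\rho=\frac{u(\rho\,\cdot)}{H(\rho)}.$$
We say that $u$ has {\it frequency} $\lambda$ at the origin if $H(\rho)>0$ for small $\rho$ and $\rho H'(\rho)/H(\rho)\to\lambda$ as $\rho\to0$. By Almgren's monotonicity formula and its truncated versions \cite{CSS,GR}, the frequency exists whenever $u$ vanishes to an order less than $m$. Along subsequences, $\tilde u_\rho$ then converges to a nonzero $\lambda$-homogeneous solution with $f=0$, called a {\it blow-up}. The question is whether the blow-up depends on the subsequence.

Uniqueness is known at a list of special frequencies. The free boundary points of frequency $1+s$, called {\it regular points}, are treated in \cite{ACS,CSS}. For even integer frequencies, uniqueness is proved in \cite{GP,GR}, and a logarithmic rate for $s=1/2$ in \cite{CSV1}. For $s=1/2$ and odd frequencies, see \cite{FRS,SY1,CV1}. Savin and Yu \cite{SY2} treat the half-space solutions of frequency $7/2$ in $\R^3$. Uniqueness also holds at almost every free boundary point for the $(n-1)$-dimensional measure \cite{CSV3}, where the blow-ups depend on two variables only \cite{FS}. In all these results the blow-ups belong to explicit families. For $n\ge2$ there is no classification of homogeneous solutions.

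For minimal surfaces and harmonic maps, Simon's theorem \cite{Sim1} gives uniqueness without any classification, provided one tangent cone has an isolated singularity. Its counterpart for the one-phase Bernoulli problem is due to Engelstein, Spolaor and Velichkov \cite{ESV} for minimizers, and to Carducci and Velichkov \cite{CV2} for stationary solutions. To our knowledge, the counterpart for the thin obstacle problem was open, even for $s=1/2$. We prove it here.

\begin{defi}\label{def:iso}{\bf (Isolated singularity)}\\
Let $p\not\equiv0$ be a solution of (\ref{eq:thin}) in $\R^{n+1}$ with $f=0$, homogeneous of degree $\lambda>0$. We say that $p$ has an isolated singularity if\\
{\bf i)} every free boundary point $x\neq0$ of $p$ is regular;\\
{\bf ii)} $\lim_{t\to0^+}t^a\dd_tp(x,t)<0$ at every interior point $x\ne0$ of the contact set of $p$.
\end{defi}
In other words, every contact point of $p$ other than the origin has one of the two lowest frequencies, $2s$ or $1+s$.

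\begin{theo}\label{th:main}{\bf (Uniqueness of the blow-up)}\\
Let $u$ be a solution of (\ref{eq:thin}) with frequency $\lambda\in(0,m)$ at the origin. Assume that $\tilde u_{\rho_j}\to p$ in $L^2(S,\mu)$ along a sequence $\rho_j\to0$, where $p$ is a $\lambda$-homogeneous solution with an isolated singularity. Then $p$ is the only blow-up of $u$ at the origin. Moreover, there are constants $A_0,C,\rho_0>0$, and an exponent $\omega>0$ depending only on $p$, such that
\begin{equation}\label{eq:main}
\sup_{B_\rho}|u-A_0p|\le C\rho^\lambda|\log\rho|^{-\omega}\qquad\mbox{for }0<\rho<\rho_0.
\end{equation}
\end{theo}

Let $E=S\cap\{t=0\}$ and $\Lambda=E\cap\{p=0\}$. The boundary $\Gamma$ of $\Lambda$ in $E$ is a smooth compact hypersurface of $E$, possibly empty (see Theorem \ref{th:css}). We denote by $\nu$ its unit normal in $E$ pointing out of $\Lambda$.

\begin{theo}\label{th:fb}{\bf (Structure of the free boundary)}\\
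Under the assumptions of Theorem \ref{th:main}, let $f=0$. Then for small $\rho>0$, the free boundary points of $u$ with $|x|=\rho$ are regular, and they form the set
$$\big\{\rho\,\big(y\cos\Psi(\rho,y)+\nu(y)\sin\Psi(\rho,y)\big):\ y\in\Gamma\big\}.$$
Here $\Psi$ is smooth, and $|\Psi|+|\nabla_y\Psi|+\rho|\dd_\rho\Psi|\to0$ uniformly as $\rho\to0$.
\end{theo}

\begin{rem}\rm
Solutions of non-integer degree with an isolated singularity exist for all $n$ and $s$. Write $x=(\sigma,x')$, $r=\sqrt{\sigma^2+t^2}$ and $U=((r+\sigma)/2)^s$. Let $\Pi_j$ be the Jacobi polynomial $P_j^{(-s,s)}$, so that $\Pi_3(1)>0>\Pi_3(-1)$. By (\ref{eq:M}) and (\ref{eq:polar}) below, for small $\e>0$ an example of degree $3+s$ is
$$p=U\Big(r^3\Pi_3(\sigma/r)+\e\big(|x'|^2-\tfrac{n-1}5r^2\big)(\sigma-sr)\Big).$$
Its linearized equation is solved by $U(k-r^2\Delta k/6)$ for every cubic form $k(x')$. For $n\ge3$, most of these functions bend the free boundary, so they are not tangent to the family of half-space solutions.
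\end{rem}

\begin{rem}\rm
The theorems say nothing about blow-ups with a ray of contact points of frequency at least $2$. We do not settle the uniqueness question at such points.
\end{rem}

\subsection{The energy near a homogeneous solution}

Theorem \ref{th:main} follows from an inequality for the Weiss energy
$$W(v)=\int_{B_1}|t|^a|\nabla v|^2-\lambda\int_Sv^2\,d\mu.$$
Let $\HH$ be the space of even functions in $H^1(S,\mu)$, and let $K=\{\phi\in\HH:\ \phi\ge0\mbox{ on }E\}$. From now on, $p$ is a $\lambda$-homogeneous solution with an isolated singularity and $\|p\|=1$.

\begin{theo}\label{th:epi}{\bf (Logarithmic epiperimetric inequality)}\\
There are $\delta_0,\e_0>0$ and $\gamma\in(0,1)$, depending on $p$, with the following property. Let $\phi\in K$ satisfy $\|\phi-p\|\le\delta_0$, and let $z$ be its $\lambda$-homogeneous extension. Then there is an even function $\tilde z\in H^1(B_1,|t|^a)$, nonnegative on $\{t=0\}$ and equal to $\phi$ on $S$, such that
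$$W(\tilde z)\le W(z)-\e_0\min\{1,W(z)_+\}^{1+\gamma}.$$
\end{theo}

\begin{theo}\label{th:gap}{\bf (Rigidity of the degree)}\\
There is $\delta>0$, depending on $p$, such that every $\lambda'$-homogeneous solution $q$ with $\|q-p\|+|\lambda'-\lambda|\le\delta$ has $\lambda'=\lambda$. In particular, for given $n$ and $s$, the solutions with an isolated singularity have only countably many degrees.
\end{theo}

The difficulty is that the constraint $\phi\in K$ is not analytic. We minimize the spherical energy over $K$, with a penalization of finitely many moments, and we prove that the minimum is an analytic function of the parameters. To do so, we move $\Gamma$ until the coefficient of the leading singularity along it vanishes. Donaldson \cite{Don} uses this idea for two-valued harmonic functions, together with the Nash--Moser theorem. Here the change of variables is chosen so that no derivative is lost, and the analytic implicit function theorem applies. Weighted H\"older spaces and the implicit function theorem are used in a related way in \cite{KRS}. The passage from a {\L}ojasiewicz inequality to an epiperimetric inequality follows the principle of \cite{ESV,CSV2}.

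\subsection{Organization of the paper}

Section \ref{sec:class} lists the known results that we need. In Section \ref{sec:lin} we prove a pointwise expansion along $\Gamma$ and use it to solve the linearized problem. The analyticity of the reduced energy is proved in Section \ref{sec:an}. We deduce Theorems \ref{th:epi} and \ref{th:gap} in Section \ref{sec:epi}, and Theorems \ref{th:main} and \ref{th:fb} in Section \ref{sec:decay}.

\subsection{Notation}
$$\begin{array}{ll}
\langle\cdot,\cdot\rangle&\mbox{- the scalar product of }L^2(S,\mu)\\[2pt]
\hat\lambda=\lambda(\lambda+n-2s)&\mbox{- the eigenvalue associated with }\lambda\\[2pt]
L\phi=|t|^{-a}\dv_S(|t|^a\nabla_S\phi)+\hat\lambda\phi&\mbox{- the operator on the sphere}\\[2pt]
F(\phi)=\int_S(|\nabla_S\phi|^2-\hat\lambda\phi^2)\,d\mu&\mbox{- the spherical energy}\\[2pt]
F(\phi,\chi)&\mbox{- the associated bilinear form}
\end{array}$$
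All function spaces on $S$ consist of functions that are even in $t$. We fix $\alpha\in(0,1)$. Constants may depend on $n,s,\alpha$ and $p$, and in Section \ref{sec:decay} also on $u$ and $f$.

\section{Classical results}\label{sec:class}

\begin{theo}\label{th:css}{\bf (Regular points)}\\
Let $v$ solve (\ref{eq:thin}) with $f=0$.\\
{\bf i)} The functions $v$, $\nabla_xv$ and $t^a\dd_tv$ are H\"older continuous in $B_{1/2}\cap\{t\ge0\}$, with norms at most $C\sup_{B_1}|v|$.\\
{\bf ii)} At a free boundary point, Almgren's quotient is nondecreasing in the radius. Its limit, the frequency, is either $1+s$ or at least $2$.\\
{\bf iii)} Near a regular point, the free boundary is a $C^\infty$ hypersurface of $\R^n$, with the contact set on one side.\\
{\bf iv)} Let $V=(r+x_1)^s(x_1-sr)$ with $r=\sqrt{x_1^2+t^2}$. For each $\e>0$ there is $\delta>0$ such that, if $|v-V|\le\delta$ in $B_1$, then $\dd_ev\ge0$ in $B_\delta$ for all unit vectors $e\in\R^n$ with $e_1\ge\e$.
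\end{theo}
Parts i) and ii) are in \cite{CSS}, and iv) is the directional monotonicity argument of \cite[Section 7]{CSS}. For iii), see \cite{DS,KPS} if $s=1/2$ and \cite{JN,KRS} in general.

\begin{theo}\label{th:stv}{\bf (Estimates for weighted equations)}\\
Let $v$ be an even function of finite energy and let $f$ be even.\\
{\bf i)} Let $a'>-1$ and $\dv(|t|^{a'}\nabla v)=|t|^{a'}f$ in $B_1$. Then for every $k\ge0$,
$$\|v\|_{C^{k+2,\alpha}(B_{1/2})}\le C\big(\|v\|_{L^2(B_1,|t|^{a'})}+\|f\|_{C^{k,\alpha}(B_1)}\big).$$
{\bf ii)} If $v=0$ on $\{t=0\}$ and $\dv(|t|^a\nabla v)=|t|^{a+2s}f$ for $t\ne0$, with $f$ bounded, then $v/|t|^{2s}$ is locally a finite energy solution of the equation in i) with $a'=2-a$.\\
{\bf iii)} If $v\ge0$ and $\dv(|t|^a\nabla v)\ge-M|t|^a$ in $B_1$ with $M\ge0$, then $\sup_{B_{1/2}}v\le C(\|v\|_{L^2(B_1,|t|^a)}+M)$.
\end{theo}
These statements are taken from \cite{STV1}, \cite{STV2} and \cite{FKS} respectively. They apply to $L$ through the $\lambda$-homogeneous extension.

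\begin{theo}\label{th:loj}{\bf ({\L}ojasiewicz inequality, \cite{Loj})}\\
Let $G$ be real analytic near $\xi_0\in\R^N$, with $G(\xi_0)=0$. There are $\gamma\in(0,1)$ and $C>0$ such that $|G|^{1+\gamma}\le C|\nabla G|^2$ near $\xi_0$.
\end{theo}

\section{Pointwise estimates for the linearized problem}\label{sec:lin}

We first introduce coordinates around $\Gamma$. We then prove the pointwise expansion, assuming two lemmas whose proofs are given in Subsection \ref{sub:lem}. The last subsection solves the linear problem.

\subsection{Coordinates and function spaces}

Write the points of $S$ other than the poles as $(\sqrt{1-t^2}\,\bar x,t)$ with $\bar x\in E$. Then
\begin{equation}\label{eq:L}
L=(1-t^2)\Big(\dd_t^2+\frac at\dd_t\Big)-nt\dd_t+\frac{\Delta_E}{1-t^2}+\hat\lambda .
\end{equation}
Near $\Gamma$ we write $\bar x=y\cos\sigma+\nu(y)\sin\sigma$ with $y\in\Gamma$. The metric of $E$ is $d\sigma^2+g_\sigma$, where $g_\sigma(\zeta,\zeta)=|\zeta\cos\sigma+d\nu(\zeta)\sin\sigma|^2$. In a fixed finite atlas of $\Gamma$,
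\begin{equation}\label{eq:DE}
\Delta_E=\dd_\sigma^2+h\,\dd_\sigma+\Delta_{g_\sigma},\qquad\Delta_{g_\sigma}=g^{ij}\dd_i\dd_j+h^i\dd_i .
\end{equation}
The coefficients $h,g^{ij},h^i$ are smooth in $y$ and extend holomorphically in $\sigma$ to a complex disc around $0$.

We extend $\sigma$ from a neighborhood of $\Gamma$ to a smooth even function on $S$, negative on $\Lambda\setminus\Gamma$ and positive on $E\setminus\Lambda$. We set
$$r=\sqrt{\sigma^2+t^2},\qquad U=\Big(\frac{r+\sigma}2\Big)^s,\qquad\LL w=U^{-1}L(Uw).$$
The function $U$ is smooth and positive off $\Lambda$. Near $\Lambda\setminus\Gamma$ it equals $|t|^{2s}(2r-2\sigma)^{-s}$. For small $r_0$, the set $T=\{r<r_0\}$ is a tube with coordinates $(y,\sigma,t)$. If $\Gamma$ is empty, we take $\sigma=\pm1$ and $T=\emptyset$, and all the statements below that concern $\Gamma$ are void.

In $T$ we have
\begin{equation}\label{eq:dU}
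\dd_\sigma U=\frac srU,\qquad t\dd_tU=s\Big(1-\frac\sigma r\Big)U,\qquad\Big(\dd_\sigma^2+\dd_t^2+\frac at\dd_t\Big)U=0 .
\end{equation}
It follows that
\begin{equation}\label{eq:M}
U^{-1}\Big(\dd_\sigma^2+\dd_t^2+\frac at\dd_t\Big)(Uw)=\MM w:=w_{\sigma\sigma}+w_{tt}+\frac{2s}rw_\sigma+\Big(1-\frac{2s\sigma}r\Big)\frac{w_t}t .
\end{equation}
With $(\sigma,t)=(r\cos\theta,r\sin\theta)$, this reads
\begin{equation}\label{eq:polar}
\MM=\dd_r^2+\frac2r\dd_r+\frac1{r^2}\mathcal J,\qquad\mathcal J=\dd_\theta^2+\frac{\cos\theta-2s}{\sin\theta}\,\dd_\theta .
\end{equation}
In the variable $\cos\theta$, the operator $\mathcal J$ is the Jacobi operator with parameters $(-s,s)$. Hence $\mathcal J\,\Pi_j(\cos\theta)=-j(j+1)\Pi_j(\cos\theta)$, with $\Pi_1(\cos\theta)=\cos\theta-s$. In particular
$$\MM r^\beta=\beta(\beta+1)r^{\beta-2},\qquad\MM(\sigma-sr)=0 .$$

For $X\in S\setminus\Gamma$, let $B_X\subset S$ be the ball of center $X$ and radius $c_0r(X)$, where $c_0$ is so small that $r$ is comparable to $r(X)$ on $4B_X$. Let $\|\cdot\|^*_{k,B}$ be the $C^{k,\alpha}$ norm on a ball $B$, computed after rescaling $B$ to unit size. We denote by $C^k_\beta$ the space of even functions on $S\setminus\Gamma$ with finite norm
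$$\|w\|_{C^k_\beta}=\sup_Xr(X)^{-\beta}\|w\|^*_{k,B_X}.$$
The weights $\beta$ add under products. Since $w$ is even, $w\mapsto w_t/t$ is bounded from $C^{k+2}_\beta$ to $C^k_{\beta-2}$, and $w_t/t=w_{tt}$ on $\{t=0\}$. From (\ref{eq:L})--(\ref{eq:M}) we get, in $T$,
\begin{equation}\label{eq:LL}
\LL w=(1-t^2)\MM w+\frac{\Delta_{g_\sigma}w}{1-t^2}+\frac{s\,h(y,0)}r\,w+c_1r^2w_{\sigma\sigma}+c_2w_\sigma+c_3tw_t+c_4w,
\end{equation}
with $c_1,\dots,c_4\in C^0_0$.

Let $\phi=Uw$ be a bounded even function of finite energy in $2B_X$, which vanishes on $\Lambda$ and solves $L\phi=Uf$ weakly off $\Lambda$. Then
\begin{equation}\label{eq:schauder}
\|w\|^*_{2,B_X}\le C\Big(r(X)^{-s}\sup_{2B_X}|\phi|+r(X)^2\|f\|^*_{0,2B_X}\Big).
\end{equation}
Indeed, after rescaling, this is Theorem \ref{th:stv} i) near $E\setminus\Lambda$, Theorem \ref{th:stv} i) and ii) near $\Lambda$, and the usual Schauder estimate away from $E$. In the same way, $w$ is smooth if $f$ is. Since $U\le r^s$, the first term on the right is at most $C\sup_{2B_X}|w|$.

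We shall work in the Banach spaces
$$Y=C^0_{\alpha-1},\qquad\DD=\{w\in C^2_0:\ \LL w\in Y\},\qquad\|w\|_\DD=\sup|w|+\|\LL w\|_Y .$$
By (\ref{eq:schauder}), this norm controls the norm of $C^2_0$.

\subsection{A pointwise expansion}

Given $y_0\in\Gamma$, we use normal coordinates $y$ on $\Gamma$ centered at $y_0$, and we set $Q_\rho=\{|y|<\rho,\ 0<r<\rho\}$. If $n=2$ there is no variable $y$. We fix $\rho_1>0$ so small that these coordinates are valid on $Q_{4\rho_1}\subset T$ for all $y_0$. Let $\mathcal P$ be the space of functions
$$P=k(1+\kappa r)+k'\cdot y+b(\sigma-sr),\qquad\mbox{where }\kappa=-\frac s2h(y_0,0),$$
with the norm $|P|=|k|+|k'|+|b|$. By (\ref{eq:LL}) and the choice of $\kappa$,
\begin{equation}\label{eq:LP}
\|\LL P\|^*_{0,B_X}\le C|P|\,\frac{|y|+r}r\qquad\mbox{for }X=(y,\sigma,t)\in Q_{2\rho_1}.
\end{equation}

\begin{pro}\label{pro:exp}{\bf (Pointwise expansion)}\\
For every $w\in\DD$ and $y_0\in\Gamma$ there is $P\in\mathcal P$ such that $|P|\le C\|w\|_\DD$ and
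$$\sup_{Q_\rho}|w-P|\le C\|w\|_\DD\,\rho^{1+\alpha}\qquad\mbox{for }0<\rho\le\rho_1.$$
\end{pro}
Expansions of this kind in slit domains are due to De Silva and Savin \cite{DS}, and to Jhaveri and Neumayer \cite{JN} for general $s$. We prove the form that we need by contradiction and blow-up, in the manner of \cite{Sim2,LM}. The proof uses the following two lemmas.

\begin{lem}\label{lem:bar}{\bf (Bound up to the edge)}\\
Let $\rho\le\rho_1$ and let $w\in C^2(Q_{2\rho})$ be even. Then
$$\sup_{Q_\rho}|w|\le C\sup_{Q_{2\rho}}\Big((r/\rho)^s|w|+\rho\,r|\LL w|\Big).$$
\end{lem}

\begin{lem}\label{lem:liou}{\bf (Liouville theorem)}\\
Let $v$ be even and $C^2$ in $\R^{n-2}\times(\R^2\setminus\{0\})$. If $\MM v+\Delta_yv=0$ and $|v|\le C(1+|y|+r)^{1+\alpha}$, then $v=k+k'\cdot y+b(\sigma-sr)$ for some constants $k,k',b$.
\end{lem}

\pf{Proposition \ref{pro:exp}}
Let $P_\rho$ be a best uniform approximation of $w$ on $Q_\rho$ by elements of $\mathcal P$. Define
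$$\Theta(\rho)=\sup\Big\{\varrho^{-1-\alpha}\sup_{Q_\varrho}|w-P_\varrho|:\ \rho\le\varrho\le\rho_1,\ y_0\in\Gamma,\ \|w\|_\DD\le1\Big\}\le\rho^{-1-\alpha}.$$
For $P\in\mathcal P$, the quantity $\sup_{Q_\rho}|P|$ is comparable to $|k|+\rho(|k'|+|b|)$. Thus, if $\|w\|_\DD\le1$ and $\rho\le\varrho\le\min(2\rho,\rho_1)$, the coefficients of $P_\rho-P_\varrho$ satisfy
\begin{equation}\label{eq:dyad}
|k|+\rho(|k'|+|b|)\le C\Theta(\rho)\rho^{1+\alpha}.
\end{equation}
If $\Theta$ is bounded, a dyadic summation of (\ref{eq:dyad}) shows that $P_\rho$ converges to an element $P$ with the required properties. Assume therefore that $\Theta$ is unbounded.

\step{Step 1: The blow-up sequence}
We can choose functions $w_j$ with $\|w_j\|_\DD\le1$, base points $y_j$ and radii $\rho_j\to0$ such that $\Theta_j=\Theta(\rho_j)\to\infty$ and
\begin{equation}\label{eq:half}
\sup_{Q_{\rho_j}}|w_j-P_j|\ge\tfrac12\Theta_j\rho_j^{1+\alpha},
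\end{equation}
where $P_j$ is the best approximation of $w_j$ on $Q_{\rho_j}$. Put
$$v_j=\frac{(w_j-P_j)(\rho_j\,\cdot)}{\Theta_j\rho_j^{1+\alpha}}.$$
Summing (\ref{eq:dyad}) over the dyadic scales above $\rho_j$, we obtain $|P_j|\le C\Theta_j$ and
$$\sup_{Q_R}|v_j|\le CR^{1+\alpha}\qquad\mbox{for }1\le R\le\rho_1/\rho_j .$$
Let $\LL_j$ be the rescaled operator, defined by $\LL_j(w(\rho_j\cdot))=\rho_j^2(\LL w)(\rho_j\cdot)$. By (\ref{eq:LP}),
\begin{equation}\label{eq:rhs}
r|\LL_jv_j|\le C\big(\Theta_j^{-1}r^\alpha+\rho_j^{1-\alpha}(|y|+r)\big).
\end{equation}
Likewise, the $C^{0,\alpha}$ norms of $\LL_jv_j$ tend to zero on compact subsets of $\{r>0\}$.

\step{Step 2: The limit and the contradiction}
By (\ref{eq:schauder}), a subsequence of $v_j$ converges in $C^2_{\rm loc}(\{r>0\})$ to a function $v$. By (\ref{eq:LL}), this function satisfies the assumptions of Lemma \ref{lem:liou}, so that $v=k+k'\cdot y+b(\sigma-sr)$.

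Let $\kappa_j$ be the value of $\kappa$ at $y_j$. The function $\tilde P_j=v+k\kappa_j\rho_jr$ is the rescaling of an element of $\mathcal P$, and $r\LL_j\tilde P_j\to0$ uniformly on $Q_2$ by (\ref{eq:LP}). The functions $v_j-\tilde P_j$ are uniformly bounded on $Q_2$ and tend to zero locally uniformly in $\{r>0\}$. Hence $r^s(v_j-\tilde P_j)\to0$ uniformly on $Q_2$. Lemma \ref{lem:bar} and (\ref{eq:rhs}) now give $\sup_{Q_1}|v_j-\tilde P_j|\to0$. Since $P_j$ is a best approximation, this contradicts (\ref{eq:half}).\qed

\begin{cor}\label{cor:trace}{\bf (Trace on the edge)}\\
Every $w\in\DD$ extends continuously to $S$, and $\|w|_\Gamma\|_{C^{1,\alpha}(\Gamma)}\le C\|w\|_\DD$. Let $\DD_0=\{w\in\DD:\ w|_\Gamma=0\}$. For $w\in\DD_0$ we have
\begin{equation}\label{eq:D0}
\|w\|_{C^2_1}+\|\nabla_yw\|_{C^1_\alpha(T)}\le C\|w\|_\DD,
\end{equation}
and there is a continuous function $b$ on $\Gamma$ such that
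\begin{equation}\label{eq:b}
w=b(y)(\sigma-sr)+O(r^{1+\alpha}),\qquad w_\sigma=b(y)\Big(1-\frac{s\sigma}r\Big)+O(r^\alpha).
\end{equation}
\end{cor}

\pf{Corollary \ref{cor:trace}}
Proposition \ref{pro:exp} gives the continuity at $y_0$, with $w(y_0)=k$, and the bound $|w|_\Gamma(y)-k-k'\cdot y|\le C\|w\|_\DD|y|^{1+\alpha}$. As $y_0$ is arbitrary, the $C^{1,\alpha}$ estimate follows.

If $w|_\Gamma=0$, then $k=0$ and $k'=0$ at every $y_0$. We apply (\ref{eq:schauder}) to $w-b(y_0)(\sigma-sr)$ at the points $X=(y_0,\sigma,t)$ and find
$$\|w-b(y_0)(\sigma-sr)\|^*_{2,B_X}\le C\|w\|_\DD\,r(X)^{1+\alpha}.$$
Since $\sigma-sr$ does not depend on $y$, this gives (\ref{eq:D0}) and (\ref{eq:b}). Finally, $b$ is the uniform limit of $w(y,\sigma,0)/((1-s)\sigma)$ as $\sigma\to0^+$, so it is continuous.\qed

\subsection{Proof of the two lemmas}\label{sub:lem}

\pf{Lemma \ref{lem:bar}}
We rescale to $\rho=1$ and still write $\LL$ for the operator. We may assume that $|w|\le r^{-s}$ and $|\LL w|\le r^{-1}$ in $Q_2$. By (\ref{eq:LL}), we have $\LL r^\beta=(\beta(\beta+1)+O(r))r^{\beta-2}$, uniformly in $\rho$. For $|y_1|<1$ and $\e>0$, set
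$$\mathcal B=2-r^{1/2}+|y-y_1|^2r^{-s}+\e r^{-(1+s)/2}.$$
Recall that $\beta(\beta+1)<0$ for $-1<\beta<0$. Hence there is $\delta\in(0,1/4)$, independent of $\rho$, $y_1$ and $\e$, such that
$$\LL\mathcal B\le-\tfrac34r^{-3/2}+Cr^{-1}\le-r^{-1}\qquad\mbox{in }\Omega=\{|y-y_1|<1,\ 0<r<\delta\}.$$
The quotient $w/\mathcal B$ tends to zero as $r\to0$, and it is at most $\delta^{-s}$ on the rest of $\dd\Omega$.

Suppose that its supremum $M$ exceeds $\delta^{-s}$. Then $w-M\mathcal B$ has a zero maximum at a point of $\Omega$. At this point $\LL(w-M\mathcal B)\le0$. This also holds if $t=0$, because there $w_t/t=w_{tt}$ and the total coefficient $2-2s\sigma/r$ of $w_{tt}$ is positive. But $\LL(w-M\mathcal B)\ge(M-1)/r>0$, a contradiction.

The same argument applies to $-w$, so $|w|\le\delta^{-s}\mathcal B$ in $\Omega$. We take $y=y_1$ and let $\e\to0$. This bounds $w$ on $Q_1\cap\{r<\delta\}$, and the bound is clear for $r\ge\delta$.\qed

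\pf{Lemma \ref{lem:liou}}
We have $\mathcal J=\varpi^{-1}\dd_\theta(\varpi\,\dd_\theta)$ with $\varpi=\sin\theta\,\cot^{2s}(\theta/2)$. The functions $\Pi_j(\cos\theta)$ form an orthogonal basis of $L^2((0,\pi),\varpi)$. Let
$$v_j(y,r)=\int_0^\pi v\,\Pi_j(\cos\theta)\,\varpi\,d\theta .$$
Since $v$ is even and $C^2$, we have $v_\theta=O(\sin\theta)$, and we can integrate by parts without boundary terms. Thus
$$\Big(\Delta_y+\dd_r^2+\frac2r\dd_r-\frac{j(j+1)}{r^2}\Big)v_j=0 .$$
Let $\mathcal Y_j$ be a nonzero spherical harmonic of degree $j$ on the unit sphere of $\R^3$. Then $v_j(y,|\zeta|)\mathcal Y_j(\zeta/|\zeta|)$ is harmonic in $\R^{n-2}\times(\R^3\setminus\{0\})$ and bounded on bounded sets. It therefore extends harmonically across $\{\zeta=0\}$. Its growth is subquadratic, so it is affine. It follows that $v_j=0$ for $j\ge2$, that $v_1$ is a constant multiple of $r$, and that $v_0$ is an affine function of $y$.\qed

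\subsection{Solvability of the linear problem}

The embedding $\HH\subset L^2(S,\mu)$ is compact. Hence there are finitely many eigenfunctions $\chi_1,\dots,\chi_N$ such that
$$F(\phi)+(\hat\lambda+2)\sum_j\langle\phi,\chi_j\rangle^2\ge2\|\phi\|^2\qquad\mbox{for }\phi\in\HH .$$
We approximate $(\hat\lambda+2)^{1/2}\chi_j$ in $L^2(S,\mu)$ by even functions $e_j\in C_c^\infty(S\setminus E)$, and we set $\ell\phi=(\langle\phi,e_j\rangle)_j\in\R^N$. If the approximation is close enough, then
\begin{equation}\label{eq:coer}
\QQ(\phi):=F(\phi)+|\ell\phi|^2\ge\|\phi\|^2\qquad\mbox{for }\phi\in\HH .
\end{equation}
Consequently $\QQ$ is coercive on $\HH$. We write $\xi\cdot e=\sum_j\xi_je_j$, and we take $r_0$ so small that all the $e_j$ vanish on $T$.

\begin{pro}\label{pro:iso}{\bf (The linear isomorphism)}\\
{\bf i)} The operator $\mathcal Aw=\LL w-U^{-1}\ell(Uw)\cdot e$ is an isomorphism from $\DD$ onto $Y$.\\
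{\bf ii)} The function $w_0=p/U$ belongs to $\DD_0$, and its coefficient $b_0$ in (\ref{eq:b}) is positive. Moreover $w_0/\sigma\ge c>0$ on $E\setminus\Gamma$.
\end{pro}

\pf{Proposition \ref{pro:iso}}
Let $\HH_\Lambda$ be the closure in $\HH$ of the even functions in $C_c^\infty(S\setminus\Lambda)$. From (\ref{eq:dU}) we get
\begin{equation}\label{eq:energy}
\int_{\{r<\e\}}\Big(|\nabla U|^2+\frac{U^2}{r^2}\Big)d\mu\le C\e .
\end{equation}

\step{Step 1: Injectivity}
The operator $\mathcal A$ is clearly bounded. If $w\in\DD$, then $\phi=Uw$ belongs to $\HH$ by (\ref{eq:energy}). It is continuous and vanishes on $\Lambda$, so $\phi\in\HH_\Lambda$. If $\mathcal Aw=0$, then $F(\phi,\chi)+\ell\phi\cdot\ell\chi=0$ for all $\chi\in\HH_\Lambda$. Taking $\chi=\phi$ gives $\phi=0$.

\step{Step 2: Surjectivity}
Let $f\in Y$. By (\ref{eq:energy}), $Uf\in L^2(S,\mu)$. The Lax--Milgram lemma gives $\phi\in\HH_\Lambda$ with $L\phi=Uf+\ell\phi\cdot e$ off $\Lambda$. Then $L|\phi|\ge-Cr^{s-1}$ weakly on $S$. On the other hand, (\ref{eq:L}) gives $Lr^{1+s}\ge(1+s)(2-s)r^{s-1}-C$. Theorem \ref{th:stv} iii), applied to $|\phi|+Cr^{1+s}$, shows that $\phi$ is bounded.

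By (\ref{eq:schauder}), the function $w=\phi/U$ belongs to $C^2_{-s}$. It is bounded by Lemma \ref{lem:bar}, and so it belongs to $C^2_0$ by (\ref{eq:schauder}) again. Thus $w\in\DD$ and $\mathcal Aw=f$.

\step{Step 3: Proof of ii)}
The function $p$ is bounded, vanishes on $\Lambda$ and solves $Lp=0$ off $\Lambda$. As in Step 2, $w_0\in\DD$. At each point of $\Gamma$, the order of vanishing of $p$ is exactly $1+s$. A nonzero value of $w_0$ at such a point would make this order equal to $s$, so $w_0\in\DD_0$. A zero of $b_0$ would make it at least $1+s+\alpha$, so $b_0$ does not vanish. Since $p\ge0$ on $E$, we have $b_0>0$.

The lower bound for $w_0/\sigma$ near $\Gamma$ now follows from (\ref{eq:b}). Away from $\Gamma$, it follows from the positivity of $p$ on $E\setminus\Lambda$ and from Definition \ref{def:iso} ii), because
\begin{equation}\label{eq:flux}
\lim_{t\to0^+}t^a\dd_t(Uw)=2s(4|\sigma|)^{-s}w\qquad\mbox{on }\Lambda\setminus\Gamma .
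\end{equation}
\qed

\section{Analyticity of the reduced energy}\label{sec:an}

For $\xi\in\R^N$ we define
$$I_\xi(\phi)=F(\phi)+|\ell\phi-\xi|^2,\qquad G(\xi)=\min_KI_\xi .$$
The quadratic part of $I_\xi$ is the coercive form $\QQ$, and $K$ is closed and convex. Hence there is a unique minimizer $\phi_\xi$, and
\begin{equation}\label{eq:convex}
I_\xi(\phi)\ge G(\xi)+\QQ(\phi-\phi_\xi)\qquad\mbox{for all }\phi\in K .
\end{equation}
The key result of the paper is the following one.

\begin{pro}\label{pro:an}{\bf (Analytic reduction)}\\
The function $G$ is real analytic near $\xi_0=\ell p$. Moreover $G(\xi_0)=0$, and $\nabla G(\xi)=2(\xi-\ell\phi_\xi)$ near $\xi_0$.
\end{pro}

We look for $\phi_\xi$ with a free boundary of the form $\{\sigma=\psi(y)\}$, and we begin by pulling the equation back to the fixed edge $\Gamma$.

\subsection{The change of variables}

Given a function $\psi$ on $\Gamma$, we split it by a fixed partition of unity. In each chart we convolve the corresponding piece with an even mollifier at scale $r$, and we add the results. This defines a function $\EE\psi$ of $(y,r)$ in $T$, linear in $\psi$ and smooth for $r>0$. The usual estimates for mollifiers give
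\begin{equation}\label{eq:ext}
\begin{array}{ll}
\psi\in C^{0,\alpha}:&\EE\psi-\psi=O(r^\alpha),\quad\nabla^k\EE\psi=O(r^{\alpha-k})\ \ (k\ge1),\\[3pt]
\psi\in C^{1,\alpha}:&\nabla^k(\EE\psi-\psi)=O(r^{1+\alpha-k})\ \ (k=0,1),\quad\nabla^k\EE\psi=O(r^{1+\alpha-k})\ \ (k\ge2).
\end{array}
\end{equation}
Here $\nabla$ is taken in all the variables $(y,\sigma,t)$, and the constants are proportional to the norm of $\psi$.

Let $\eta(r)$ be a smooth cut-off function, equal to $1$ near $r=0$ and supported in $\{r<r_0/2\}$. For small $\psi\in C^{1,\alpha}(\Gamma)$ we set
\begin{equation}\label{eq:Sigma}
M_\psi=\big(1+g^{ij}(y,\psi)\,\dd_i\psi\,\dd_j\psi\big)^{1/2},\qquad\Sigma=\sigma+\eta\,\big(\EE\psi+\sigma\,\EE(M_\psi-1)\big),\qquad J=\dd_\sigma\Sigma .
\end{equation}
The stretching by $M_\psi$ compensates for the tilt of the new edge. By (\ref{eq:ext}), we have $|J-1|\le C\|\psi\|_{C^{1,\alpha}}$ and
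\begin{equation}\label{eq:Sest}
\begin{array}{c}
\Sigma=\psi+O(r),\qquad J=M_\psi+O(r^\alpha),\qquad\dd_i\Sigma=\dd_i\psi+O(r^\alpha),\\[3pt]
\dd_t\Sigma=O(r^\alpha),\qquad\nabla^k\Sigma=O(r^{1+\alpha-k})\quad(k\ge2).
\end{array}
\end{equation}

For real $\psi$, the map $\Phi_\psi(y,\sigma,t)=(y,\Sigma,t)$, extended by the identity outside $T$, is a bi-Lipschitz homeomorphism of $S$. It is a smooth diffeomorphism off $\Gamma$, and it commutes with the reflection in $t$. We define the operator $L_\psi$ by
$$L_\psi(\phi\circ\Phi_\psi)=(L\phi)\circ\Phi_\psi .$$
Explicitly, $L_\psi$ is obtained from (\ref{eq:L}) and (\ref{eq:DE}) by evaluating the coefficients at $(y,\Sigma)$ and by replacing $\dd_\sigma,\dd_i,\dd_t$ with
$$D_\sigma=J^{-1}\dd_\sigma,\qquad D_i=\dd_i-(\dd_i\Sigma)D_\sigma,\qquad D_t=\dd_t-(\dd_t\Sigma)D_\sigma .$$
The coefficients are holomorphic in $\sigma$. Therefore these formulas define $L_\psi$ for small complex valued $\psi$ as well, and (\ref{eq:Sest}) still holds.

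\begin{lem}\label{lem:hol}{\bf (No loss of regularity)}\\
The map $(\psi,w)\mapsto U^{-1}L_\psi(Uw)$ is holomorphic with values in $Y$, for $\psi$ near $0$ in $C^{1,\alpha}(\Gamma)$ and $w\in\DD_0$. Here all three spaces are complexified.
\end{lem}

\pf{Lemma \ref{lem:hol}}
Let $v=Uw$ with $\|w\|_\DD\le1$. All the inclusions below come with bounds that are uniform in $w$ and in small $\psi$.

\step{Step 1: Derivatives of $v$}
By (\ref{eq:dU}), the operator $\dd_\sigma$ maps $UC^k_\beta$ to $UC^{k-1}_{\beta-1}$, and $t\dd_t$ maps $UC^k_\beta$ to $UC^{k-1}_\beta$. Since $U$ does not depend on $y$, estimate (\ref{eq:D0}) gives, in $T$,
\begin{equation}\label{eq:dv}
v_\sigma,\ v_i,\ tv_{\sigma t}\in UC^0_0,\qquad v_{\sigma\sigma}\in UC^0_{-1},\qquad v_{\sigma i},\ v_{ij}\in UY .
\end{equation}

\step{Step 2: The terms containing $D_t$}
Write $D_t=\dd_t-t\tau\dd_\sigma$ with $\tau=\dd_t\Sigma/(tJ)$. As $\Sigma$ is even, (\ref{eq:Sest}) gives $\tau\in C^1_{\alpha-1}$. We have
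$$\Big(D_t^2+\frac atD_t\Big)v-\Big(\dd_t^2+\frac at\dd_t\Big)v=-2\tau\,tv_{\sigma t}-\big((1+a)\tau+t\tau_t\big)v_\sigma+t^2\tau\,\dd_\sigma(\tau v_\sigma)$$
and $tD_tv-t\dd_tv=-t^2\tau v_\sigma$. By (\ref{eq:dv}), both right hand sides belong to $UY$.

\step{Step 3: The terms coming from $\Delta_E$}
The first order terms belong to $UC^0_0\subset UY$. Writing $\Sigma_i=\dd_i\Sigma$, the second order terms are
\begin{align*}
D_\sigma^2v&=J^{-2}v_{\sigma\sigma}+D_\sigma(J^{-1})\,v_\sigma,\\
D_iD_jv&=J^{-2}\Sigma_i\Sigma_jv_{\sigma\sigma}+v_{ij}-J^{-1}(\Sigma_iv_{\sigma j}+\Sigma_jv_{\sigma i})-D_i(\Sigma_j/J)\,v_\sigma .
\end{align*}
The coefficients of $v_\sigma$ belong to $C^0_{\alpha-1}$, and the others to $C^0_0$. So all the terms which do not contain $v_{\sigma\sigma}$ belong to $UY$. Together with Step 2, this shows that
$$L_\psi v-Lv-\frac{Z-1}{1-t^2}\,v_{\sigma\sigma}\in UY,\qquad\mbox{where }Z=\frac{1+g^{ij}(y,\Sigma)\Sigma_i\Sigma_j}{J^2}.$$
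By (\ref{eq:Sest}) and the definition of $M_\psi$, we have $Z-1=O(r^\alpha)$ and $\nabla Z=O(r^{\alpha-1})$. Hence $Z-1\in C^0_\alpha$, and $(Z-1)v_{\sigma\sigma}\in UY$. Since $Lv\in UY$, we conclude that $U^{-1}L_\psi v$ is bounded in $Y$.

\step{Step 4: Holomorphy}
At each point with $t\ne0$, the value of $U^{-1}L_\psi(Uw)$ is a holomorphic function of $(\psi,w)$. The norm of $Y$ is equivalent to a supremum of moduli of finite linear combinations of such values. A locally bounded map which is holomorphic against a norming family of functionals is holomorphic, by Cauchy's formula.\qed

\subsection{Proof of Proposition \ref{pro:an}}

By Lemma \ref{lem:hol}, the map
$$\mathcal N(\psi,w,\xi)=U^{-1}\big(L_\psi(Uw)-(\ell(Uw)-\xi)\cdot e\big)$$
is real analytic from a neighborhood of $(0,w_0,\xi_0)$ in $C^{1,\alpha}(\Gamma)\times\DD_0\times\R^N$ to $Y$. It vanishes at $(0,w_0,\xi_0)$.

\step{Step 1: The differential is invertible}
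Since $M_{\e\psi}=1+O(\e^2)$, the derivative of $\Sigma$ at $0$ in the direction $\psi$ is $\eta\,\EE\psi$. At points with $t\neq0$ we have $L_{\e\psi}(p\circ\Phi_{\e\psi})=0$. Differentiating at $\e=0$, we obtain
$$D_\psi\mathcal N(0,w_0,\xi_0)\,\psi=-\LL(\mathcal T\psi),\qquad\mathcal T\psi:=\eta\,\EE\psi\;\frac{\dd_\sigma p}U=\eta\,\EE\psi\,\Big(\dd_\sigma w_0+\frac srw_0\Big).$$
The function $\mathcal T\psi$ is smooth off $\Gamma$, because $w_0$ is. It is bounded by $C\sup|\psi|$, by (\ref{eq:D0}). The identity above shows that $\|\LL(\mathcal T\psi)\|_Y\le C\|\psi\|_{C^{1,\alpha}}$. By (\ref{eq:schauder}), the operator $\mathcal T$ is therefore bounded from $C^{1,\alpha}(\Gamma)$ to $\DD$. From (\ref{eq:b}) we read off its trace:
$$(\mathcal T\psi)|_\Gamma=(1-s^2)\,b_0\,\psi .$$
Taking $\psi=1$ and using Corollary \ref{cor:trace}, we see that $b_0\in C^{1,\alpha}(\Gamma)$. Since $b_0>0$, the map $(\psi,w)\mapsto w-\mathcal T\psi$ is an isomorphism from $C^{1,\alpha}(\Gamma)\times\DD_0$ onto $\DD$.

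Finally $\ell(U\mathcal T\psi)=0$, because the $e_j$ vanish on $T$. Thus the differential of $\mathcal N$ in $(\psi,w)$ is
$$(\psi,w)\longmapsto\mathcal A(w-\mathcal T\psi).$$
It is an isomorphism by Proposition \ref{pro:iso}. The analytic implicit function theorem gives an analytic map $\xi\mapsto(\psi_\xi,w_\xi)$ near $\xi_0$, equal to $(0,w_0)$ at $\xi_0$, with $\mathcal N(\psi_\xi,w_\xi,\xi)=0$.

\step{Step 2: The solution is the minimizer}
Let $\Phi=\Phi_{\psi_\xi}$ and $\phi=(Uw_\xi)\circ\Phi^{-1}\in\HH$. Since $\Phi$ is the identity outside $T$, we have $\ell\phi=\ell(Uw_\xi)$ and
$$L\phi=(\ell\phi-\xi)\cdot e\qquad\mbox{for }t\ne0 .$$
On $E$ we have $r=|\sigma|$, and (\ref{eq:D0}) gives $|w_\xi-w_0|\le C|\sigma|\,\|w_\xi-w_0\|_\DD$. By Proposition \ref{pro:iso} ii), it follows that $w_\xi/\sigma>0$ on $E\setminus\Gamma$ for $\xi$ near $\xi_0$.

Let $\vartheta=\lim_{t\to0^+}t^a\dd_t\phi$. On $\Phi(E\setminus\Lambda)$ we have $\phi>0$, and $\vartheta=0$ because $\phi$ is even and $C^2$ there. On $\Phi(\Lambda\setminus\Gamma)$ we have $\phi=0$, and $\vartheta\circ\Phi$ is given by (\ref{eq:flux}) with $w=w_\xi$, because $\Phi$ preserves $t$. Thus $\vartheta$ is negative and bounded there. In summary, $\phi\in K$, $\vartheta\le0$ and $\phi\,\vartheta=0$.

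For a smooth even function $\chi$, an integration by parts gives
\begin{equation}\label{eq:EL}
F(\phi,\chi)+(\ell\phi-\xi)\cdot\ell\chi=-2\int_E\chi\,\vartheta .
\end{equation}
There is no contribution from $\Phi(\Gamma)$. Indeed, a cut-off at distance $\e$ from this set produces an error of at most $C\e^{-1}\int_{\{r<C\e\}}|\nabla(Uw_\xi)|\,d\mu$. This is $O(\e^{2-s})$, by (\ref{eq:D0}), (\ref{eq:energy}) and the Cauchy--Schwarz inequality.

By density, (\ref{eq:EL}) holds for all $\chi\in\HH$. Its right hand side is nonnegative for $\chi\in K-\phi$. This is the variational inequality for the convex functional $I_\xi$, so $\phi=\phi_\xi$.

\step{Step 3: Conclusion}
The map $\xi\mapsto\ell\phi_\xi=\ell(Uw_\xi)$ is analytic. By minimality,
$$|\ell\phi_{\xi'}-\xi'|^2-|\ell\phi_{\xi'}-\xi|^2\le G(\xi')-G(\xi)\le|\ell\phi_\xi-\xi'|^2-|\ell\phi_\xi-\xi|^2 .$$
Hence $\nabla G(\xi)=2(\xi-\ell\phi_\xi)$, and $G$ is analytic. Finally $\phi_{\xi_0}=p$, and (\ref{eq:EL}) with $\chi=p$ gives $G(\xi_0)=F(p)=0$.\qed

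\section{The epiperimetric inequality}\label{sec:epi}

Let $\phi\in K$ with $\|\phi-p\|\le\delta_0$, where $\delta_0$ is small. We set
$$\xi=\ell\phi,\qquad d=\phi-\phi_\xi,\qquad R=F(\phi)-G(\xi).$$
Then $I_\xi(\phi)=F(\phi)$ and $\xi-\ell\phi_\xi=\ell d$. By (\ref{eq:coer}) and (\ref{eq:convex}),
\begin{equation}\label{eq:R}
R\ge\QQ(d)\ge\|d\|^2,\qquad F(\phi_\xi)=F(\phi)-R-|\ell d|^2 .
\end{equation}
Proposition \ref{pro:an} and Theorem \ref{th:loj} give $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:loj}
|G(\xi)|^{1+\gamma}\le C|\ell d|^2\le C\|d\|^2 .
\end{equation}

\pf{Theorem \ref{th:epi}}
Let $D=2\lambda+n-2s>0$. For a function $\rho^\lambda\chi(\rho,\cdot)$ in polar coordinates, an integration by parts in $\rho$ gives
$$W(\rho^\lambda\chi)=\int_0^1\rho^{D-1}\big(F(\chi)+\rho^2\|\dd_\rho\chi\|^2\big)\,d\rho .$$
In particular $W(z)=F(\phi)/D$. For $0\le\tau\le1$, the function $\phi-\tau d$ belongs to $K$. By (\ref{eq:R}) and the inequality $F(d)\ge-|\ell d|^2$,
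$$F(\phi-\tau d)=(1-\tau)F(\phi)+\tau F(\phi_\xi)-\tau(1-\tau)F(d)\le F(\phi)-\tau R .$$
We take $\tilde z=\rho^\lambda(\phi-\e(1-\rho)d)$, with $\e$ small depending on $D$. Then
$$W(\tilde z)\le W(z)-\frac{\e R}{D(D+1)}+\frac{\e^2\|d\|^2}{D+2}\le W(z)-cR .$$
On the other hand, (\ref{eq:R}) and (\ref{eq:loj}) give $D\,W(z)=R+G(\xi)\le R+CR^{1/(1+\gamma)}$. Hence $R\ge c\min\{1,W(z)_+\}^{1+\gamma}$.\qed

\pf{Theorem \ref{th:gap}}
Let $\beta=\lambda'(\lambda'+n-2s)-\hat\lambda$. The restriction of $q$ to $S$ satisfies
$$F(q)=\beta\|q\|^2,\qquad F(q,\chi-q)\ge\beta\langle q,\chi-q\rangle\quad\mbox{for }\chi\in K .$$
We use the notation above with $\phi=q$, and we take $\chi=\phi_\xi$. Expanding $F(\phi_\xi)=F(q-d)$, we find
$$\|d\|^2\le R=2F(q,d)-\QQ(d)\le C|\beta|\,\|d\| .$$
Thus $\|d\|\le C|\beta|$ and $R\le C\beta^2$. By (\ref{eq:loj}),
$$|\beta|\,\|q\|^2=|R+G(\xi)|\le C\beta^2+C|\beta|^{2/(1+\gamma)} .$$
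For small $\delta$ this forces $\beta=0$, that is, $\lambda'=\lambda$.

The pairs $(p,\lambda)$ formed by a normalized solution with an isolated singularity and its degree make up a separable metric space. We have shown that $\lambda$ is locally constant on it, so it takes countably many values.\qed

\section{Decay estimates and the proof of Theorems \ref{th:main} and \ref{th:fb}}\label{sec:decay}

\pf{Theorem \ref{th:main}}
Let $\delta=(m-\lambda)/2$. Since $\rho H'/H\to\lambda$, we have $H(\rho)\ge c\rho^{\lambda+\delta}$ for small $\rho$. Hence $\tilde u_\rho$ solves (\ref{eq:thin}) with a right hand side bounded by $C\rho^\delta$. We set
$$N(\rho)=\int_{B_1}|t|^a|\nabla\tilde u_\rho|^2,\qquad\mathcal W(\rho)=W(\tilde u_\rho)=N(\rho)-\lambda,\qquad A(\rho)=\|\rho\,\dd_\rho\tilde u_\rho\|^2 .$$
The identities and differential inequalities below hold for almost every small $\rho$.

\step{Step 1: Two identities}
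The outer variation of the minimization problem gives
$$\frac{\rho H'}H=\langle\tilde u_\rho,X\cdot\nabla\tilde u_\rho\rangle=N+O\big(\rho^\delta(1+\sqrt N)\big),$$
where we used the Poincar\'e inequality for the error. Therefore $N$ is bounded and $\mathcal W\to0$. The function $\rho\dd_\rho\tilde u_\rho=X\cdot\nabla\tilde u_\rho-(\rho H'/H)\tilde u_\rho$ is orthogonal to $\tilde u_\rho$ on $S$, so
$$\|X\cdot\nabla\tilde u_\rho\|^2=A+N^2+O(\rho^\delta).$$
The radial inner variation gives the Rellich identity
$$\|\nabla\tilde u_\rho\|^2=(n-2s)N+2\|X\cdot\nabla\tilde u_\rho\|^2+O(\rho^\delta).$$
A direct differentiation gives $\rho N'=\|\nabla\tilde u_\rho\|^2-(n-2s)N-2N\rho H'/H$. Combining these relations, we obtain
\begin{equation}\label{eq:two}
\rho\,\mathcal W'=2A+O(\rho^\delta),\qquad F(\tilde u_\rho)=D\,\mathcal W+\mathcal W^2+A+O(\rho^\delta).
\end{equation}
The first identity shows that $\mathcal W\ge-C\rho^\delta$. Put $\mathcal V=\mathcal W+\rho^{\delta/2}$. Then $\mathcal V\to0$, and for small $\rho$
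\begin{equation}\label{eq:V}
\mathcal V>0,\qquad|\mathcal W|\le\mathcal V,\qquad\rho\,\mathcal V'\ge2A+c\rho^{\delta/2}.
\end{equation}

\step{Step 2: A differential inequality}
Assume that $\|\tilde u_\rho-p\|\le\delta_0$, and let $z$ be the $\lambda$-homogeneous extension of $\tilde u_\rho|_S$. Let $v$ be the solution with $f=0$ and the same boundary values as $\tilde u_\rho$. It minimizes $W$, and it is bounded in $H^1(B_1,|t|^a)$. The minimality of $\tilde u_\rho$ and Theorem \ref{th:epi} give
$$\mathcal W\le W(v)+C\rho^\delta\le W(z)-\e_0\min\{1,W(z)_+\}^{1+\gamma}+C\rho^\delta .$$
Recall that $W(z)=F(\tilde u_\rho)/D$. By (\ref{eq:two}), we deduce that
$$\min\{1,W(z)_+\}^{1+\gamma}\le C(A+\mathcal V^2+\rho^\delta),\qquad\mathcal V\le W(z)+C\rho^{\delta/2}.$$
As $\mathcal V$ is small and $\gamma<1$, these two bounds imply $\mathcal V^{1+\gamma}\le C(A+\rho^{\delta/2})$. Together with (\ref{eq:V}), this gives
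\begin{equation}\label{eq:ode}
\rho\,\mathcal V'\ge c\,(A+\mathcal V^{1+\gamma})\ge c\sqrt A\;\mathcal V^{(1+\gamma)/2}.
\end{equation}

\step{Step 3: Convergence on the sphere}
Let $[\rho',\rho'']$ be an interval of small radii on which $\|\tilde u_\rho-p\|\le\delta_0$. By (\ref{eq:ode}),
\begin{equation}\label{eq:length}
\|\tilde u_{\rho'}-\tilde u_{\rho''}\|\le\int_{\rho'}^{\rho''}\sqrt A\,\frac{d\rho}\rho\le C\,\mathcal V(\rho'')^{(1-\gamma)/2}.
\end{equation}
Choose $j$ so large that $\|\tilde u_{\rho_j}-p\|+C\,\mathcal V(\rho_j)^{(1-\gamma)/2}<\delta_0$. By (\ref{eq:length}) and the continuity of $\rho\mapsto\tilde u_\rho$ in $L^2(S,\mu)$, we have $\|\tilde u_\rho-p\|<\delta_0$ for all $\rho\le\rho_j$. Thus (\ref{eq:ode}) and (\ref{eq:length}) hold on the whole of $(0,\rho_j]$.

Integrating $\rho\mathcal V'\ge c\mathcal V^{1+\gamma}$, we get $\mathcal V\le C|\log\rho|^{-1/\gamma}$. Letting $\rho'\to0$ along the given sequence in (\ref{eq:length}), we obtain
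$$\|\tilde u_\rho-p\|\le C|\log\rho|^{-\omega},\qquad\omega=\frac{1-\gamma}{2\gamma}.$$
This proves the uniqueness of the blow-up.

\step{Step 4: The expansion}
We have $|\rho H'/H-\lambda|\le C\mathcal V$, which is integrable for $d\rho/\rho$. Hence $H(\rho)/\rho^\lambda=A_0+O(|\log\rho|^{-2\omega})$ for some $A_0>0$. The function $u_\rho=\rho^{-\lambda}u(\rho\,\cdot)$ thus satisfies $\|u_\rho-A_0p\|\le C|\log\rho|^{-\omega}$. Integrating over the radii, we get the same bound in $L^2(B_2,|t|^a)$.

Both $u_\rho$ and $A_0p$ solve a thin obstacle problem, so
$$\dv\big(|t|^a\nabla|u_\rho-A_0p|\big)\ge-C\rho^{m-\lambda}|t|^a\qquad\mbox{in }B_2 .$$
Estimate (\ref{eq:main}) now follows from Theorem \ref{th:stv} iii).\qed

\pf{Theorem \ref{th:fb}}
By (\ref{eq:main}) and Theorem \ref{th:css} i), the functions $u_\rho$ and $t^a\dd_tu_\rho$ converge locally uniformly in $\{t\ge0\}$ to $A_0p$ and $A_0t^a\dd_tp$. Consider a compact subset of $\{t=0\}\setminus\{0\}$ which does not meet the free boundary of $p$. On this set, and for small $\rho$, the function $u_\rho$ is positive where $p>0$. Where $p=0$, it has a negative weighted normal derivative by Definition \ref{def:iso} ii), and so it vanishes. Hence the free boundary of $u_\rho$ approaches that of $p$ in a neighborhood of $S$.

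Fix $y_0\in\Gamma$ and a small $\e>0$. By Propositions \ref{pro:exp} and \ref{pro:iso}, the blow-up of $p$ at $y_0$ is a positive multiple of the function $V$ of Theorem \ref{th:css} iv), with the $x_1$ axis along $\nu(y_0)$. So there is a ball around $y_0$, independent of $\rho$, in which $\dd_eu_\rho\ge0$ for all small $\rho$ and all unit vectors $e\in\R^n$ with $e\cdot\nu(y_0)\ge\e$. In a smaller ball, the free boundary of $u_\rho$ is then a graph in the direction $\nu(y_0)$, with Lipschitz constant at most $2\e$.

Almgren's quotient of $p$ at $y_0$ is less than $2$ at some fixed small radius. The same holds for $u_\rho$ at all the free boundary points near $y_0$, if $\rho$ is small. By Theorem \ref{th:css} ii) and iii), these points are regular and the graph is smooth.

We cover $\Gamma$ by finitely many such balls. As $\e$ is arbitrary, the free boundary of $u_\rho$ converges to that of $p$ near $S$ as a $C^1$ graph. Scaling back gives the statement.\qed

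\end{document}
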